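# Flow Spanners: Sparsifying Multi-Commodity Flow Below the Flow-Cut Gap

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every undirected graph with capacities and lengths has a *flow spanner*: a reweighted subgraph with $\tilde O(n^{1+1/r})$ edges such that each of the two graphs can be routed in the other with congestion and stretch $(1+\delta)(2r-1)$. Thus $n^{1+\epsilon}$ edges preserve all multi-commodity flows up to a constant factor. The previous bound, obtained from cut sparsifiers, loses the $\Theta(\log n)$ flow-cut gap and does not control lengths. Our trade-off is optimal under the Erdős girth conjecture. With larger constants, a flow spanner can be built in $O(m^{1+\epsilon})$ time.

We also show that *every* spectral sparsifier of accuracy $n^{-1/(2r)}/\mathrm{polylog}(n)$ achieves the same congestion. Consequently, one pass over a dynamic stream and $\tilde O(n^{1+1/r})$ space suffice to approximate every concurrent flow instance within $(1+\delta)(2r-1)$.

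## 1 Introduction

Graph sparsification replaces an $n$-vertex graph by a sparse subgraph that behaves like it. For distances, spanners with $O(n^{1+1/r})$ edges have stretch $2r-1$ [ADDJS93]. For cuts, and hence single-commodity flows, $\tilde O(n/\xi^2)$ reweighted edges give accuracy $1\pm\xi$ [BK96], and the same holds for the Laplacian quadratic form [SS11, BSS12].

No comparable theorem was available for *multi-commodity* flow. A spanner may send all traffic through one edge. A cut sparsifier preserves routability up to the flow-cut gap, so the two graphs route in each other with congestion $O(\log n)$ [LR99, LLR95, AR98]. For sparsifiers of constant accuracy this loss is real, as the complete graph and a bounded-degree expander show. Tree-based representations also lose $\Theta(\log n)$ [Räc08].

Length-constrained methods avoid cuts. The low-step emulators of Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak [HHLRS24] and the low-congestion spanners of Chuzhoy and Parter [CP25] preserve lengths up to a constant, but lose a small power of $n$ in congestion. A constant loss was known for the complete graph, where the question amounts to approximating average distances in all metrics [BGS07]. Vertex flow sparsifiers [Chu12, CTY26] remove non-terminals, and do not help when every vertex is a terminal.

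This leaves a basic question: *can $n^{1+\epsilon}$ edges preserve all multi-commodity flows up to a constant factor?* For general graphs, we know of no earlier construction with $o(n^2)$ edges and an $o(\log n)$ loss.

### 1.1 Our Results

We answer the question with the optimal constant, and preserve lengths as well.

**Theorem 1.1 (Flow Spanners (informal)).** *For every integer $r\ge1$ and $\delta>0$, every graph $G$ has a reweighted subgraph $H$ with $\tilde O(n^{1+1/r})$ edges such that any flow in either graph can be rerouted in the other, increasing its congestion and its path lengths by a factor of at most $(1+\delta)(2r-1)$.*

Two further results accompany it.

- **Optimality:** Under the girth conjecture, every subgraph with $o(n^{1+1/r})$ edges can be forced to lose $(2r+1)^2-o(1)$ as the product of the congestions in the two directions. Unconditionally, a constant loss requires $n^{1+\Omega(1)}$ edges.
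- **Fast Construction:** The subgraph of Theorem 1.1 is found in polynomial time. If the factor is relaxed to $2^{\mathrm{poly}(1/\epsilon)}r$, the subgraph and both routings are found in $O(m^{1+\epsilon})$ time.

Our second theorem shows that the flow-cut gap is no obstacle once cuts are matched accurately enough.

**Theorem 1.2 (From Cuts to Flows (informal)).** *Suppose that the cuts of two graphs agree up to $1\pm\xi$, where $\xi\le\log^{-4}n$. Then each can be routed in the other with congestion $O(1+\log n/\log(1/\xi))$. If their Laplacians agree up to $1\pm n^{-1/(2r)}/\mathrm{poly}(\log n/\delta)$, the congestion is $(1+\delta)(2r-1)$.*

So any spectral sparsification algorithm, run at this accuracy, sparsifies multi-commodity flows. We derive a one-pass streaming algorithm with approximation $(1+\delta)(2r-1)$ and space $\tilde O(n^{1+1/r})$, again optimal under the girth conjecture. The cut sparsifier bound gave only $O(\log n)$. The result contrasts with single distances, which a constant-accuracy spectral sparsifier can stretch polynomially [FKN21].

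### 1.2 Our Techniques

Our fast construction uses the principle by which [HHLRS24] beat the flow-cut gap in running time. Suppose that, for every choice of edge costs, flow can be routed on few-step paths at a constant-factor increase in cost. Then congestion can be boosted down to that constant, and other losses of order $n^\epsilon$ affect only the running time. Similarly, in our other results such losses affect only the *size* of a sparsifier.

**Step 1: Low-Step Routing in a Sample.** We sample $\tilde O(n^{1+1/r})$ edges. For any costs on the sample and any threshold, the cheap edges have a spanner. There are few enough spanners for a union bound, so each one serves about the same fraction of the original edges as of the sampled edges. Duality then routes almost all of each graph in the other, with $2r-1$ steps and congestion $2r-1$. Counting small certificates is a standard device in random sampling; compare [KKT95].

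**Step 2: Routing the Remaining Edges.** Recursing directly on the unrouted edges would add up the congestion over $\log n$ levels. We instead spend capacity in thin slices, and set an edge aside as soon as one of its slices fails. For the fast algorithm, each slice is routed by the low-step flow algorithm of [HHLRS24], whose $n^\epsilon$ congestion we boost away as they do, following [GK07].

**Step 3: Differences of Cuts.** The flow-cut gap measures how well a metric is approximated by a *positive* combination of cuts. When cuts agree in both directions, we may also *subtract* them. Ball growing [AP90, LR99] gives a signed combination with distortion about $2r-1$, at the price of an overlap of $n^{1/r}$. The accuracy of the sparsifier absorbs the overlap.

## 2 Overview

Section 3 fixes notation and states the tools we use. Section 4 reduces flow spanners to a low-step routing problem and proves Theorem 1.1. Section 5 solves that routing problem quickly. Section 6, which is independent of Sections 4 and 5, proves Theorem 1.2, and Section 7 applies it. Section 8 contains the lower bounds.

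## 3 Preliminaries

Graphs are undirected, have no parallel edges, and share an $n$-element vertex set $V$. We identify a graph $X$ with its capacity function on unordered pairs, so a demand is also a graph. We write $|X|$ for its total capacity, $X(Z)$ for the capacity of a set $Z$ of pairs, $\partial_X(S)$ for the capacity of the cut $(S,V\setminus S)$, and $L_X$ for its Laplacian. The input $G=(V,E)$ has $m$ edges, capacities $u$ and lengths $\ell$.

**Assumption 3.1.** *The capacities and lengths of input graphs and demands are positive integers bounded by a fixed polynomial in $n$.*

Throughout, $1\le r\le\log n$ is an integer and $t=2r-1$. The notation $\tilde O$ hides $\mathrm{poly}(\log n/\delta)$.

**Flows and Embeddings.** A flow $F$ in $Y$ gives nonnegative values to paths of $Y$. Its *value* is their sum, $F(e)$ is the total through $e$, and its *congestion* is $\max_eF(e)/Y(e)$. It has *$t$ steps* if its paths have at most $t$ edges. It *partially routes* $X$ if it sends at most $X(e)$ between the ends of each pair $e$.

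If it sends exactly $X(e)$ for every $e$, it is an *embedding* of $X$ into $Y$. An embedding has *length slack* $s$ if each path used for $e$ has length at most $s\ell(e)$. We let $\mathrm{cong}_Y(X)$ be the least congestion of an embedding.

Embeddings compose. Given one with congestion $\sigma$ and length slack $s$, any flow in $X$ becomes a flow in $Y$ for the same demand. Its congestion grows by a factor of at most $\sigma$, and its path lengths by a factor of at most $s$.

**Definition 3.2 (Flow Spanners).** A *$(t',s,\sigma)$-flow spanner* of $G$ is a subgraph $H$, with new capacities and the same lengths, such that each of $G$ and $H$ embeds into the other with $t'$ steps, length slack $s$ and congestion $\sigma$.

**Known Results.** For a pseudometric $d$ on $V$, put $X(d)=\sum_eX(e)d(e)$.

**Fact 3.3 (Duality [Iri71, OK71]).** *$\mathrm{cong}_Y(X)\le\sigma$ if and only if $X(d)\le\sigma Y(d)$ for every pseudometric $d$.*

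**Fact 3.4 (Spanners [ADDJS93]).** *Every edge set on $V$ has a subset $K$ of at most $2n^{1+1/r}$ edges that joins the ends of each of its edges by a path of at most $t$ edges.*

The next statement is [HHLRS24, Theorem 8.1] with its parameter $\epsilon$ rescaled. The total length of $F$ under lengths $z$ is $\sum_eF(e)z(e)$.

**Theorem 3.5 (Low-Step Flow [HHLRS24]).** *For each constant $\epsilon>0$ there are $s=2^{\mathrm{poly}(1/\epsilon)}$ and $\kappa=O(n^\epsilon)$ with the following property. Given a graph $Y$ with lengths and a demand $X$, both satisfying Assumption 3.1, and bounds $t,T\ge1$, one can list the paths of a flow $F$ in $Y$ partially routing $X$ such that*

1. *$F$ has $st$ steps, total length at most $sT$ and congestion at most $\kappa$, and*
2. *its value is at least that of every flow partially routing $X$ with $t$ steps, total length at most $T$ and congestion at most $1$.*

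*The running time is $(|E(X)|+|E(Y)|)\,\mathrm{poly}(t)\,n^\epsilon$.*

## 4 Flow Spanners: Existence

This section proves the formal version of Theorem 1.1.

**Theorem 4.1 (Existential).** *For every $\delta\in(0,1]$, $G$ has a $(t,(1+\delta)t,(1+\delta)t)$-flow spanner with $O(r^2\delta^{-6}n^{1+1/r}\log^6n)$ edges. It can be found in polynomial time with high probability.*

We may assume $\delta\ge1/n$, since otherwise $G$ itself meets the size bound. We give the construction as a reduction, so that Section 5 can reuse it.

Call a pair $(X,Y)$ *$\eta$-routable* if some flow in $Y$ with $t$ steps and congestion at most $t$ partially routes $X$ and has value at least $(1-\eta)|X|$. A *$(t',\sigma)$-solver* takes an $\eta$-routable pair and returns a flow in $Y$ with $t'$ steps and congestion at most $\sigma$ that partially routes $X$ and has value at least $(1-\eta)|X|$.

**Proposition 4.2 (Reduction).** *Let $\delta\le1/2$. With $O(\delta^{-2}\log^3n)$ calls to a $(t',\sigma)$-solver, one can find with high probability a $(t',(1+\delta)t',\sigma/(1-\delta))$-flow spanner with $O(\sigma^2\delta^{-6}n^{1+1/r}\log^6n)$ edges, together with both embeddings.*

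### 4.1 Construction and Analysis

The following lemma is the heart of the construction. We postpone its proof to Section 4.2.

**Lemma 4.3 (Sampling).** *Let $M=\lceil C\eta^{-2}n^{1+1/r}\log n\rceil$ for a large constant $C$. Draw $M$ edges of $X$ independently, with probabilities proportional to capacity. Let each draw contribute capacity $|X|/M$ to a graph $Y$. With high probability, both $(X,Y)$ and $(Y,X)$ are $\eta$-routable.*

We first make the two partial routings compatible.

**Lemma 4.4 (One Round).** *Given $X$, two solver calls yield with high probability a reweighted subgraph $H_X$ with at most $M$ edges and a demand $D\le X$ such that*

1. *$|D|\ge(1-(\sigma+1)\eta)|X|$, and*
2. *$D$ embeds into $H_X$, and $H_X$ embeds into $X$, each with $t'$ steps and congestion $\sigma$.*

*Proof.* Sample $Y$ by Lemma 4.3, and note that $|Y|=|X|$. Call the solver on $(Y,X)$, and let $H_X\le Y$ be the demand it routes. Then $H_X$ embeds into $X$ as required, and $|Y|-|H_X|\le\eta|X|$.

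Next call the solver on $(X,Y)$ to get a flow $F$ in $Y$. For each edge $f$ of $Y$, put $\rho(f)=H_X(f)/Y(f)\in[0,1]$. Multiply the value of each path $P$ by $\min_{f\in P}\rho(f)$, and let $D$ be the demand now routed. The load of $f$ is at most $\rho(f)\sigma Y(f)=\sigma H_X(f)$. The value lost is at most
$$\sum_PF(P)\sum_{f\in P}(1-\rho(f))=\sum_fF(f)(1-\rho(f))\le\sigma(|Y|-|H_X|)\le\sigma\eta|X|.\qquad\square$$

Algorithm 1 repeats this round until every edge has been routed often enough. It ignores lengths.

> **Algorithm 1:** $\mathrm{FlowSpanner}(G,\delta)$
>
> Set $L=\lfloor\log_2u(E)\rfloor+1$, $q=\lceil L/\delta\rceil$ and $\eta=\delta/(2q(\sigma+1))$. Every edge starts with no credits.
>
> 1. Repeat for $L$ phases:
>    - (a) Let $A$ be the set of edges with fewer than $q$ credits.
>    - (b) Repeat for $q$ rounds, stopping early if $A$ is empty:
>       - i. Apply Lemma 4.4 to the restriction $X$ of $G$ to $A$, obtaining $H_X$ and $D$.
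>       - ii. An edge $e\in A$ *succeeds* if $D(e)\ge(1-\delta)u(e)$, and *fails* otherwise. Give one credit to each edge that succeeds.
>       - iii. Remove from $A$ the edges that fail and the edges that have $q$ credits.
> 2. Return $H=\frac1q\sum H_X$, summed over all rounds.

We condition on the success of all applications of Lemma 4.4.

**Lemma 4.5 (Forward Mapping).** *$G$ embeds into $H$ with $t'$ steps and congestion $\sigma/(1-\delta)$.*

*Proof.* In a round, each failing edge has $u(e)-D(e)>\delta u(e)$. So the failing edges have total capacity at most $(\sigma+1)\eta\,u(A)/\delta=u(A)/(2q)$. Over a phase, their capacity is therefore at most half that of the initial set $A$.

An edge of $A$ that does not fail during a phase ends it with $q$ credits. Hence the capacity of the edges with fewer than $q$ credits at least halves in each phase. After $L$ phases it is less than $1$, so every edge has $q$ credits.

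It follows that $\frac1q\sum D\ge(1-\delta)u$ on every edge. Summing the embeddings of Lemma 4.4 embeds $\frac1q\sum D$ into $H$ with congestion $\sigma$. Scale this flow by $1/(1-\delta)$ and discard the excess. $\square$

**Lemma 4.6 (Backward Mapping).** *$H$ embeds into $G$ with $t'$ steps and congestion $(1+\delta)\sigma$.*

*Proof.* An edge succeeds at most $q$ times and fails at most once per phase. It thus lies in $A$ in at most $q+L$ rounds. In each of them, the embedding of $H_X/q$ puts load at most $\sigma u(e)/q$ on it. Finally, $(q+L)/q\le1+\delta$. $\square$

*Proof of Proposition 4.2.* Split $E$ into $O(\delta^{-1}\log n)$ classes, so that lengths within a class differ by a factor of at most $1+\delta$. Run Algorithm 1 on each class and take the union.

The classes are edge-disjoint, so Lemmas 4.5 and 4.6 give congestion at most $\sigma/(1-\delta)$ in both directions. Each path stays within one class and has at most $t'$ edges, so the length slack is $(1+\delta)t'$. Each class takes $Lq=O(\delta^{-1}\log^2n)$ rounds, and each round adds at most $M=O(\sigma^2\delta^{-4}n^{1+1/r}\log^3n)$ edges. $\square$

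*Proof of Theorem 4.1.* A maximum $t$-step flow of congestion $t$ is given by a linear program of polynomial size, using $t+1$ layers of copies of $V$. This is a $(t,t)$-solver. Apply Proposition 4.2 with $\delta/2$. $\square$

### 4.2 Proof of Lemma 4.3: Sampling

Scale so that $|X|=|Y|=1$, and let $b=\lfloor2n^{1+1/r}\rfloor$. For an edge set $K$, let $\mathrm{Far}(K)$ be the set of pairs not joined in $K$ by a path of at most $t$ edges.

**A Union Bound.** There are at most $n^{2b}$ edge sets $K$ on $V$ with $|K|\le b$. For each of them, $Y(\mathrm{Far}(K))$ is the average of $M$ independent indicators with mean $X(\mathrm{Far}(K))$. By Hoeffding's inequality, with probability at least $1-2n^{2b}e^{-2M\eta^2}$,
$$|X(\mathrm{Far}(K))-Y(\mathrm{Far}(K))|\le\eta\qquad\text{whenever }|K|\le b.\tag{1}$$
We show that (1) makes $(X,Y)$ $\eta$-routable. Since (1) is symmetric, the same then holds for $(Y,X)$.

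**The Dual.** For costs $z\ge0$ on the edges of $Y$, let $d_z(e)$ be the least cost of a path in $Y$ with at most $t$ edges between the ends of $e$. Set $d_z(e)=\infty$ if there is no such path. By linear programming duality, the maximum value of a $t$-step flow of congestion $t$ partially routing $X$ is
$$\min_{z\ge0}\Big[\,t\sum_fY(f)z(f)+\sum_eX(e)\big(1-\min\{1,d_z(e)\}\big)\Big].$$
It therefore suffices to prove, for every $z\ge0$, that
$$\sum_eX(e)\min\{1,d_z(e)\}\le t\sum_fY(f)z(f)+\eta.\tag{2}$$

**One Threshold.** Fix $\tau\in(0,1)$. Apply Fact 3.4 to the edges $f$ of $Y$ with $z(f)\le\tau/t$, obtaining $K$. A pair outside $\mathrm{Far}(K)$ has $d_z\le\tau$. An edge of $Y$ in $\mathrm{Far}(K)$ has $z>\tau/t$. Hence, by (1),
$$X(\{d_z>\tau\})\le X(\mathrm{Far}(K))\le Y(\mathrm{Far}(K))+\eta\le Y(\{z>\tau/t\})+\eta.$$
Integrating the two ends over $\tau\in(0,1)$ gives (2). $\square$

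## 5 Fast Flow Spanners via Boosting

We now replace the linear program by a close-to-linear-time solver.

**Theorem 5.1 (Algorithmic).** *For every constant $\epsilon>0$ there is $s=2^{\mathrm{poly}(1/\epsilon)}$ such that an $(sr,sr,sr)$-flow spanner with $\tilde O(n^{1+1/r})$ edges can be computed with high probability in $O(mn^\epsilon)$ time. Both embeddings are output as explicit lists of paths.*

Theorem 3.5 alone is a solver with congestion about $n^\epsilon$. We boost it as in [HHLRS24, Section 9]. We include the argument because our version must retain the step bound.

**Lemma 5.2 (Boosted Solver).** *Let $\epsilon$ and $s$ be as in Theorem 3.5. For pairs satisfying Assumption 3.1, there is an $(st,4st)$-solver with running time $\tilde O((|E(X)|+|E(Y)|)\,n^{2\epsilon})$.*

*Proof.* Give the $m'$ edges of $Y$ the capacities $y=tY$, and let $\Lambda=\sum_fy(f)$. Since $(X,Y)$ is $\eta$-routable, some $t$-step flow $F^*$ of value at least $(1-\eta)|X|$ partially routes $X$ and respects $y$.

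Start with weights $p_1\equiv1$, and write $\Phi_i=\sum_fp_i(f)$. In iteration $i$, define integer lengths
$$z_i(f)=\left\lceil\frac{\Lambda\,p_i(f)}{y(f)\,\Phi_i}\right\rceil\in[1,\Lambda].$$
The total length of $F^*$ is at most $\sum_fy(f)z_i(f)\le2\Lambda$. So Theorem 3.5 with $T=2\Lambda$ returns an $st$-step flow $F_i$ that partially routes $X$, has value at least $(1-\eta)|X|$, and satisfies $F_i(f)\le\kappa y(f)$. Its total length is at most $2s\Lambda$, which implies
$$\sum_fp_i(f)F_i(f)/y(f)\le2s\Phi_i.$$

Update $p_{i+1}(f)=p_i(f)\big(1+F_i(f)/(\kappa y(f))\big)$. Then $\Phi_{i+1}\le(1+2s/\kappa)\Phi_i$. Run $R=\lceil\kappa\log_2(2m')\rceil$ iterations. Since $1+x\ge2^x$ on $[0,1]$, every edge $f$ satisfies
$$2^{\sum_iF_i(f)/(\kappa y(f))}\le p_{R+1}(f)\le\Phi_{R+1}\le m'e^{2sR/\kappa}.$$
The average of $F_1,\dots,F_R$ thus has load at most $(1+2s\log_2e)\,y(f)\le4st\,Y(f)$ on $f$. Averaging preserves the bounds on steps, demand and value. The time is that of $R$ calls to Theorem 3.5. $\square$

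*Proof of Theorem 5.1.* Apply Proposition 4.2 with $\delta=1/2$ and the solver of Lemma 5.2 for the parameter $\epsilon/3$. If $m\le M$, output $G$ instead.

Each pair passed to the solver has $O(m)$ edges, and satisfies Assumption 3.1 after scaling by $M$. There are $O(\log^3n)$ calls. The remaining work is sampling and rescaling paths, which is nearly linear in $m$ and in the size of the solver's output. The steps, length slack and congestion are all $2^{\mathrm{poly}(1/\epsilon)}r$. $\square$

## 6 From Cuts to Flows

In this section we ignore lengths. A graph $H$ on $V$ is a *$\xi$-cut approximation* of $G$ if $|\partial_H(S)-\partial_G(S)|\le\xi\,\partial_G(S)$ for all $S$. It is a *$\xi$-spectral approximation* if $(1-\xi)L_G\preceq L_H\preceq(1+\xi)L_G$. It need not be a subgraph of $G$, nor satisfy Assumption 3.1. Put $\chi=n^{1/r}$ in the cut case and $\chi=n^{1/(2r)}$ in the spectral case.

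**Theorem 6.1.** *There is a constant $c>0$ such that the following holds for all $\delta\in(0,1]$. If $H$ is a $\xi$-cut or $\xi$-spectral approximation of $G$ with*
$$\xi\le\frac{c\,\delta^3}{r\,\chi\log^2n},$$
*then each of $G$ and $H$ embeds into the other with congestion $(1+\delta)(2r-1)$.*

For $\xi\le\log^{-4}n$ and large $n$, taking $\delta=1$ and $r=\lceil8\log n/\log(1/\xi)\rceil$ gives the first part of Theorem 1.2.

### 6.1 Reduction to One Scale

No edge of $H$ joins two components of $G$. We may thus assume that $G$ is connected, keeping $n$ as an upper bound on $|V|$. Fix a nonzero pseudometric $d$. Let $\gamma=\delta/10$ and $\sigma=(1+3\gamma)t$. For $\theta>0$, define
$$W_\theta=\sum_{e\in E}u(e)\min\{1,d(e)/\theta\}>0.$$

**Lemma 6.2 (Far Pairs).** *For every $\theta>0$ there is a set $Z$ of pairs with $\{d>\sigma\theta\}\subseteq Z\subseteq\{d>\theta\}$ and*
$$|H(Z)-G(Z)|\le\beta W_\theta,\qquad\text{where }\beta=O(\xi\chi\gamma^{-2}\log n).$$

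*Proof of Theorem 6.1.* Let $\Theta$ be the largest value of $d$. Since $G$ is connected and its capacities are at least $1$, we have $G(d)\ge\Theta$. Summing over edges with $d(e)>0$ and using concavity of the logarithm,
$$\int_0^\Theta W_\theta\,d\theta=\sum_eu(e)d(e)\Big(1+\ln\frac\Theta{d(e)}\Big)\le G(d)\Big(1+\ln\frac{\Theta\,u(E)}{G(d)}\Big)\le\Lambda\,G(d),$$
where $\Lambda=1+\ln u(E)=O(\log n)$. Lemma 6.2 gives
$$H(\{d>\sigma\theta\})\le G(\{d>\theta\})+\beta W_\theta,\qquad G(\{d>\sigma\theta\})\le H(\{d>\theta\})+\beta W_\theta.$$
Integrating over $\theta\in(0,\Theta)$ and multiplying by $\sigma$,
$$H(d)\le\sigma G(d)+\sigma\beta\Lambda\,G(d),\qquad G(d)\le\sigma H(d)+\sigma\beta\Lambda\,G(d).$$
For small enough $c$ we have $\sigma\beta\Lambda\le\gamma$. Then $H(d)/G(d)$ and $G(d)/H(d)$ are both at most $\sigma/(1-\gamma)\le(1+\delta)t$. Apply Fact 3.3. $\square$

### 6.2 Proof of Lemma 6.2: Far Pairs

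Write $W=W_\theta$, $\lambda=n^{1/r}$, $J=\lceil\log_2(3n)\rceil$ and $\theta'=(1+2\gamma)\theta$. For disjoint vertex sets $A$ and $B$, let $Y(A,B)$ be the capacity between them in $Y$. Give each vertex the mass
$$\mu(v)=\frac Wn+\sum_{e\ni v}u(e)\min\{1,d(e)/\theta\}.$$
Then $\mu(v)\ge W/n$ and $\mu(V)\le3W$.

**Constructing a Cluster and Its Shell.** We remove clusters one at a time from a set $R$, initially $V$. For $v\in R$, let $\nu(v)=\mu(v)+G(\{v\},V\setminus R)$. Choose $v_0\in R$ maximizing $\nu$. Let $B(\rho)=\{v\in R:d(v_0,v)\le\rho\}$, and let $b(\rho)=G(B(\rho),R\setminus B(\rho))$.

Suppose $\rho$ is uniform in $[\alpha,\alpha+w]$, where $0<w\le\theta$. An edge $e$ contributes to $b(\rho)$ only if it has an end in $B(\alpha+w)$, and then with probability at most $\min\{1,d(e)/w\}$. Hence some $\rho$ in this interval satisfies
$$b(\rho)\le(\theta/w)\,\mu(B(\alpha+w)).\tag{3}$$

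Since $\nu(R)\le n\,\nu(B(0))$, there is $j\in\{0,\dots,r-1\}$ with
$$\nu(B((j+1)\theta'))\le\lambda\,\nu(B(j\theta')).\tag{4}$$

Split $[j\theta',j\theta'+\gamma\theta]$ into $J$ equal intervals. The function $\mu(B(\cdot))$ takes values in $[W/n,3W]$, so it at most doubles across one of them. By (3), that interval contains a radius $\rho$ for which the *cluster* $C=B(\rho)$ satisfies
$$b(\rho)\le(2J/\gamma)\,\mu(C).\tag{5}$$

By (3), (4) and $\mu\le\nu$, there is also a radius $\rho'\in[(j+1)\theta'-\gamma\theta,(j+1)\theta']$ with $b(\rho')\le(\lambda/\gamma)\,\nu(C)$. The *shell* of $C$ is $S=B(\rho')\setminus C$. Every edge leaving $S$ goes to $C$, to $R\setminus B(\rho')$, or to $V\setminus R$. The last kind has capacity at most $\nu(S)\le\lambda\nu(C)$. Therefore
$$\partial_G(S)\le b(\rho)+(2\lambda/\gamma)\,\nu(C).\tag{6}$$

Remove $C$, but not $S$, from $R$, and repeat until $R$ is empty. We use the subscript $i$ for the objects of step $i$.

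**Bounding the Boundaries.** Let $I$ be the capacity in $G$ between distinct clusters. Summing (5) gives
$$I=\sum_ib_i(\rho_i)\le6JW/\gamma.$$
Also $\sum_i\partial_G(C_i)=2I$ and $\sum_i\nu_i(C_i)=\mu(V)+I$. Summing (6) then gives
$$\sum_i\partial_G(S_i)=O(\lambda JW/\gamma^2).\tag{7}$$

**Defining $Z$.** Let $Z$ consist of the pairs that, for some $i$, have one end in $C_i$ and the other in $R_i\setminus(C_i\cup S_i)$. Such a pair has distance greater than $\rho_i'-\rho_i\ge\theta$.

For any other pair, let $C_i$ be the first cluster containing one of its ends. The other end lies in $C_i\cup S_i$. So the distance is at most
$$\rho_i+\rho_i'\le(2r-1)\theta'+\gamma\theta\le\sigma\theta.$$
This proves both inclusions.

**Writing $Z$ as a Difference.** A pair with ends in distinct clusters belongs to $Z$ unless its later end lies in the shell of the earlier cluster. Shells are disjoint from earlier clusters, so each such exception is counted exactly once in the second sum below. For every graph $Y$ on $V$,
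$$Y(Z)=\frac12\sum_i\partial_Y(C_i)-\sum_iY(C_i,S_i).\tag{8}$$
The first term differs between $Y=G$ and $Y=H$ by at most $\xi I$.

In the cut case, use $2Y(C,S)=\partial_Y(C)+\partial_Y(S)-\partial_Y(C\cup S)$ and subadditivity of $\partial_G$. By (7), the second term differs by at most
$$\xi\sum_i\big(\partial_G(C_i)+\partial_G(S_i)\big)=O(\xi\lambda JW/\gamma^2).$$

In the spectral case, use $Y(C,S)=-\mathbf1_C^\top L_Y\mathbf1_S$. The hypothesis implies $|f^\top(L_H-L_G)g|\le\xi\sqrt{(f^\top L_Gf)(g^\top L_Gg)}$ for all $f,g$. By Cauchy–Schwarz and (7), the second term differs by at most
$$\xi\sum_i\sqrt{\partial_G(C_i)\,\partial_G(S_i)}\le\xi\sqrt{2I\sum_i\partial_G(S_i)}=O(\xi\sqrt\lambda\,JW/\gamma^2).$$
In both cases the total is $O(\xi\chi\gamma^{-2}\log n)\,W$. $\square$

## 7 Sketching and Computing Multi-Commodity Flows

We apply Theorem 6.1 to two known algorithms. Each produces, with high probability, a $\xi$-spectral approximation that is a reweighted subgraph with $O(\xi^{-2}n\log n)$ edges. The algorithm of [SS11] takes $\tilde O(m+n/\xi^2)$ time. The algorithm of [KLMMS17] makes one pass over a stream of edge insertions and deletions and uses $\tilde O(n/\xi^2)$ space. We assume that an edge is inserted or deleted with its whole capacity, and run one copy of the latter algorithm for each binary digit of the capacities.

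**Theorem 7.1 (Streaming).** *One pass over a dynamic stream and $\tilde O(n^{1+1/r})$ space suffice to compute a summary of $G$ that, with high probability, determines $\mathrm{cong}_G(D)$ for every demand $D$ up to a factor $(1+\delta)(2r-1)$. Each estimate is obtained from a semidefinite program of polynomial size.*

*Proof.* Let $\xi$ be one third of the spectral threshold in Theorem 6.1. The summary is a $\xi$-spectral approximation $H$ of $G$.

Given $D$, maximize $\alpha$ subject to $\alpha D$ embedding with congestion $1$ into some graph $Y$ on $V$ that satisfies $(1-\xi)L_Y\preceq L_H\preceq(1+\xi)L_Y$. These constraints are linear or semidefinite in $\alpha$, $Y$ and the flow. Let $\alpha^*$ be the optimum.

The choice $Y=G$ is allowed, so $1/\alpha^*\le\mathrm{cong}_G(D)$. Every allowed $Y$ is a $3\xi$-spectral approximation of $G$, so it embeds into $G$ with congestion $(1+\delta)t$. Hence $\mathrm{cong}_G(D)\le(1+\delta)t/\alpha^*$. $\square$

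The space bound concerns the pass and the summary, not the solution of the program.

The main theorem of [HHLRS24] approximates concurrent flow with $k$ demand pairs within a constant factor in $(m+k)^{1+\epsilon}$ time. We can make the dependence on $m$ and $k$ nearly linear.

**Corollary 7.2.** *For every constant $\epsilon>0$, the value of maximum concurrent flow can be approximated within a constant factor in $\tilde O(m+k+n^{1+\epsilon})$ time, with high probability.*

*Proof.* Take $r=\lceil3/\epsilon\rceil$ and $\delta=1$. Sparsify both $G$ and the demand graph by [SS11] to the accuracy of Theorem 6.1. By composition of embeddings, this changes the optimal congestion by a factor $O(r^2)$.

Scale and round the new weights to polynomially bounded integers, losing a constant factor. Both graphs now have $\tilde O(n^{1+\epsilon/3})$ edges. Run the algorithm of [HHLRS24] on them with a sufficiently small exponent. $\square$

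## 8 Lower Bounds

Let $g_r(n)$ be the largest number of edges in an $n$-vertex graph of girth at least $2r+2$. The girth conjecture [Erd64] asserts that $g_r(n)=\Omega(n^{1+1/r})$ for fixed $r$. It is known for $r\in\{1,2,3,5\}$, and $g_r(n)=n^{1+\Omega(1/r)}$ holds unconditionally; see [TZ05].

Let $G$ be such a graph, with unit capacities and $m=g_r(n)$ edges. Any path between the ends of an edge, other than the edge itself, has at least $2r+1$ edges.

**Theorem 8.1 (Subgraphs).** *Every reweighted subgraph $H$ of $G$ with at most $\beta m$ edges satisfies*
$$\mathrm{cong}_H(G)\cdot\mathrm{cong}_G(H)\ge(2r+1)^2\,\frac{1-\beta}{1+2r\beta}.$$

*Proof.* At least $(1-\beta)m$ edges of $G$ are missing from $H$, and each must be routed on paths with at least $2r+1$ edges. So $\mathrm{cong}_H(G)\,|H|\ge(2r+1)(1-\beta)m$.

Now give cost $2r+1$ to the edges of $H$, and cost $1$ to the other edges of $G$. Every path between the ends of an edge of $H$ costs at least $2r+1$, and all edges of $G$ together cost at most $(1+2r\beta)m$. So $\mathrm{cong}_G(H)\,(1+2r\beta)m\ge(2r+1)|H|$. Multiply the two inequalities. $\square$

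Thus, under the girth conjecture, the size in Theorem 4.1 is optimal up to polylogarithmic factors. Improving its congestion to a constant below $2r-1$ requires $\Omega(n^{1+1/(r-1)})$ edges. The spectral threshold in Theorem 6.1 is likewise optimal up to polylogarithmic factors, because $\xi$-spectral sparsifiers with $O(n/\xi^2)$ edges exist [BSS12].

The last bound adapts the incompressibility argument for distance oracles [TZ05].

**Theorem 8.2 (Summaries).** *Fix $r$ and $\alpha<2r+1$. A summary that, with probability $2/3$, determines the congestion of every demand up to a factor $\alpha$ needs $\Omega(g_r(n))$ bits.*

*Proof.* Choose a constant $q$ with $(2r+1)(1-2/q)>\alpha$. Form $b=\lfloor m/q\rfloor$ disjoint blocks of $q$ edges of $G$. By the Gilbert–Varshamov bound, there are $2^{\Omega(b)}$ subgraphs, each with one edge from every block, such that any two share at most $2b/q$ edges.

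For distinct members $A$ and $B$ of this family, $\mathrm{cong}_A(A)\le1$. Counting load as in Theorem 8.1 gives $\mathrm{cong}_B(A)\ge(2r+1)(1-2/q)>\alpha$. So correct summaries of $A$ and $B$ must differ. Some fixing of the random bits is correct on two thirds of the family, and therefore produces $2^{\Omega(m)}$ distinct summaries. $\square$
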